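\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\net}[2]{\ensuremath{#1\text{-}\mathrm{net}(#2)}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\title{There is no set of six MOLS of order ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been known since 1989 that a set of mutually orthogonal Latin squares
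(MOLS) of order $10$ has at most six members. Gill and Wanless (2022) excluded
two types of relation on nets of order $10$, and suggested that their work might
lead to an upper bound of five. We prove that bound. Using theta series of a
lattice of rank $27$, we show without a computer that any \net{8}{10} would extend
to an affine plane, which is impossible by the theorem of Lam, Thiel and Swiercz.
We also show that every \net{6}{10} satisfies at least three independent
non-trivial relations, one more than was found by Dukes and Howard.
\end{abstract}

\section{Introduction}

A \net{k}{n} consists of a set $P$ of $n^2$ \emph{points} and $k$ partitions of
$P$, called \emph{parallel classes}, into \emph{lines} of size $n$, such that
lines from different classes have exactly one common point. Such a net is
equivalent to a set of $k-2$ mutually orthogonal Latin squares (MOLS) of order
$n$. We write $N(n)$ for the largest number of MOLS of order $n$. An
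\net{(n+1)}{n} is an \emph{affine plane}.

A \emph{relation} on a net is a set of lines that covers each point an even number
of times. It is \emph{trivial} if it is a union of parallel classes. The
\emph{dimension} of a net is the rank over $\F_2$ of its incidence matrix. Thus a
\net{k}{n} of dimension $r$ has $kn-k+1-r$ relations that are independent modulo
the trivial ones.

Dukes and Howard \cite{DH} proved that a \net{6}{10} has at least two such
relations, and listed eleven possible types for them. Gill and Wanless \cite{GW}
eliminated two of these types by computer. In particular, they showed that a
\net{4}{10} with a non-trivial relation does not extend to a \net{5}{10}. The
purpose of this programme is to lower the bound $N(10)\le6$, but so far that bound
has not moved. In the last section of \cite{GW} it is observed that $N(10)\le5$
would follow if certain relations on an \net{8}{10} were independent. We reach the
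same conclusion with no hypothesis, by a different route.

\begin{theorem}\label{t:main}
Every \net{8}{10} extends to an affine plane of order $10$.
\end{theorem}

Lam, Thiel and Swiercz \cite{LTS} showed that there is no projective plane, and
hence no affine plane, of order $10$. So we have:

\begin{corollary}\label{c:main}
There is no \net{8}{10}. Equivalently, $N(10)\le5$.
\end{corollary}

For the two largest cases that remain open, we strengthen the theorem of Dukes and
Howard.

\begin{theorem}\label{t:rel}
For $k\in\{6,7\}$, a \net{k}{10} has dimension at most $52$. Hence, modulo trivial
relations, a \net{6}{10} satisfies at least three independent relations and a
\net{7}{10} satisfies at least twelve.
\end{theorem}

The paper is organised as follows. Section~\ref{s:background} reviews earlier work
and states the standard results that we use. In Section~\ref{s:balanced} we study
integer functions that have the same sum on every line of an \net{8}{10}. In
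Section~\ref{s:lattice} we build a lattice from these functions, and in
Section~\ref{s:theta} we find six linear equations for its numbers of short
vectors. Section~\ref{s:completion} deduces Theorem~\ref{t:main} from these
equations, and Section~\ref{s:relations} proves Theorem~\ref{t:rel}. All of our
calculations can be checked by hand. The only computational result that we rely on
is \cite{LTS}, and it is needed only for Corollary~\ref{c:main}.

\section{Background and Definitions}\label{s:background}

A \emph{transversal} of a net is a set of points that meets every line exactly
once. The \emph{deficiency} of a \net{k}{n} is $n+1-k$. Shrikhande \cite{Shr}
showed that a net of deficiency $2$ and order $n\ne4$ extends to an affine plane.
Together with \cite{LTS}, this gives $N(10)\le6$. Bruck \cite{Bru} proved a
completion theorem for every deficiency, but for deficiency $3$ it requires $n>23$.
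The later bounds of Metsch \cite{Met} and of Koolen, Lv, Markowsky and Park
\cite{KLMP} do not reach order $10$ for this deficiency either. The analogue of
Theorem~\ref{t:main} for order $9$ is false, since there are maximal sets of five
MOLS of that order (see \cite{EW}).

These completion theorems use only the parameters of the strongly regular graph
formed by the non-collinear pairs of points. For an \net{8}{10} the parameters are
$(100,27,10,6)$, and Behbahani, Lam and \"Osterg{\aa}rd \cite{BLO} found graphs
with these parameters that do not come from Latin squares. We therefore have to
use the net itself. Its main role is to determine a rational quadratic form, much
as in the Bruck--Ryser theorem \cite{BR}.

Several of our tools are borrowed from the theory of lattices. Bannai, Munemasa
and Venkov \cite{BMV} used even lattices and Gauss sums to rule out tight spherical
designs, and Akiyama \cite{Aki} recently used theta series to rule out a strongly
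regular graph. Our signed theta series are modelled on the series of characteristic
vectors used by Elkies \cite{Elk}. Obtaining identities between coefficients from
the residue theorem is a standard device; see Borcherds \cite{Bor}.

\bigskip

Let $\Lambda$ be a positive definite lattice of rank $\rho$, with inner product
$\ip{\cdot}{\cdot}$ and dual $\Lambda^*$. Put $Q(x)=\ip xx/2$ and
$e(x)=\exp(2\pi\mathrm{i}x)$. The lattice is \emph{even} if $Q(\Lambda)\subseteq\Z$.
In that case $Q$ and $\ip{\cdot}{\cdot}$ induce non-degenerate $\Q/\Z$-valued forms
on $\DD=\Lambda^*/\Lambda$, which is called the \emph{discriminant form}. Its
\emph{Gauss sum} is $|\DD|^{-1/2}\sum_{\lambda\in\DD}e(Q(\lambda))$. Gauss sums are
multiplicative over orthogonal sums. We need the following facts.

\begin{enumerate}[label={\rm(F\arabic*)}]
\item A non-degenerate quadratic space over a finite field is the orthogonal sum of
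a hyperbolic space and an anisotropic space, its \emph{kernel}, and Witt
cancellation holds. The kernel has dimension at most $2$, and has even dimension in
characteristic $2$. The only anisotropic plane is the norm form of the quadratic
extension field. See \cite{Scha}.

\item The Witt class of the bilinear form on the $5$-part of $\DD$ depends only on
the rational space $\Lambda\otimes\Q$, and is additive over orthogonal sums. It
lies in the Witt group of $\F_5$, which has exponent $2$. See
\cite[Ch.~IV]{MH} and \cite[Ch.~5]{Scha}.

\item The Gauss sum of $\DD$ is $e(\rho/8)$. This is Milgram's formula
\cite[App.~4]{MH}.

\item For $\lambda\in\DD$, let $\Theta_\lambda(\tau)=\sum_{x\in\lambda}e(\tau Q(x))$.
Then $\Theta_\lambda(\tau+1)=e(Q(\lambda))\Theta_\lambda(\tau)$ and, by Poisson
summation \cite[Ch.~3]{Ebe},
\[
\Theta_\lambda(-1/\tau)=(\tau/\mathrm{i})^{\rho/2}|\DD|^{-1/2}
\sum_{\lambda'\in\DD}e(-\ip{\lambda}{\lambda'})\Theta_{\lambda'}(\tau).
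\]

\item Let $V$ be a discriminant form of exponent $5$, with square order and Gauss
sum $1$. Suppose that functions $F_\xi$, for $\xi\in V$, satisfy
\[
F_\xi(\tau+1)=e(Q(\xi))F_\xi(\tau),\qquad
F_\xi(-1/\tau)=\tau^6|V|^{-1/2}\sum_{\xi'\in V}e(-\ip{\xi}{\xi'})F_{\xi'}(\tau).
\]
Then $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(5)$,
acting in weight $6$, sends $F_\xi$ to $e(abQ(\xi))F_{a\xi}$. This is the formula
for the Weil representation on $\Gamma_0(5)$, in which the quadratic character is
trivial because $|V|$ is a square. See \cite[\S4]{Sche} or \cite[Lemma~5.13]{Str}.

\item The Dedekind function $\eta(\tau)=e(\tau/24)\prod_{j\ge1}(1-e(j\tau))$ has no
zeros in the upper half plane, and $\eta(-1/\tau)=(\tau/\mathrm{i})^{1/2}\eta(\tau)$.
The quotient $\eta(5\tau)^2/\eta(\tau)^{10}$ is invariant under $\Gamma_0(5)$ in
weight $-4$. See \cite[\S1.4]{Ono}.
\end{enumerate}

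We write $\Nm$ and $\Tr$ for the norm and trace from $\F_{25}$ to $\F_5$, and $\chi$
for the quadratic character of $\F_5$, with $\chi(0)=0$.

\section{Balanced Functions}\label{s:balanced}

From here until the end of Section~\ref{s:completion} we fix an \net{8}{10} on a
point set $P$. We identify each subset of $P$ with its indicator function, write
$\one$ for the all one function, and put $f\cdot g=\sum_{p\in P}f(p)g(p)$. Two
points are \emph{adjacent} if no line contains both of them. A \emph{clique} is a
set of pairwise adjacent points. A clique has at most $10$ points, and the cliques
of size $10$ are the transversals.

Let $W$ be the space of rational functions on $P$ that sum to zero on every line.
Let $V_i$ be the space of rational functions that have total zero and are constant
on each line of the $i$-th parallel class. Then
\begin{equation}\label{e:decomp}
\Q^P=\Q\one\perp V_1\perp\dots\perp V_8\perp W.
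\end{equation}
The spaces $V_i$ are isometric and have dimension $9$, so $W$ has dimension $27$.

A function $f:P\to\Z$ is \emph{balanced}, with \emph{line sum} $s$, if it sums to
$s$ on every line. We then put $\bar f=f-(s/10)\one\in W$. The vectors $\bar f$ form
a group $M$, and $\sigma(\bar f)=s\bmod10$ defines a homomorphism
$\sigma:M\to\Z/10\Z$. The \emph{norm} of $v\in M$ is $v\cdot v$, and its \emph{type}
is the pair $(\sigma(v),v\cdot v)$. Since $f$ has total $10s$,
\begin{equation}\label{e:norm}
\bar f\cdot\bar f=f\cdot f-s^2=s(10-s)+2x,\qquad\text{where }
x=\sum_{p\in P}\frac{f(p)(f(p)-1)}2\ge0.
\end{equation}

For a point $p$, define $g_p=\one+10\{p\}-\sum_{\ell\ni p}\ell$, where the sum is
over the eight lines through $p$. This function is $3$ at $p$, is $1$ at the $27$
points adjacent to $p$, and is $0$ elsewhere. It is balanced with line sum $3$, and
$\bar g_p$ has type $(3,27)$. If $f$ is balanced with line sum $s$, and $v\in W$,
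then
\begin{equation}\label{e:gp}
f\cdot g_p=10f(p)+2s,\qquad v\cdot\bar g_p=10v(p).
\end{equation}
Taking $f=g_q$ shows that two distinct points have $10$ common neighbours if they
are adjacent, and $6$ otherwise.

\subsection{Vectors of Small Norm}

\begin{lemma}\label{l:short}
If $v\in M$ has norm at most $23$, then $v$ or $-v$ has one of the types
\[
\begin{gathered}
(0,0),\ (0,16),\ (0,18),\ (0,20),\ (0,22),\\
(1,9),\ (1,21),\ (1,23),\ (2,16),\ (2,18),\ (3,21),\ (3,23).
\end{gathered}
\]
Moreover, the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item A vector of type $(0,16)$ or $(0,18)$ takes only the values $0$ and $\pm1$.
\item The vectors of type $(1,9)$ are the vectors $\bar X$, where $X$ is a
transversal.
\item The map $(X,p)\mapsto\bar g_p-\bar X$ is a bijection from the pairs in which
$X$ is a transversal and $p\in X$ to the vectors of type $(2,18)$.
\end{enumerate}
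\end{lemma}

\begin{proof}
Replacing $v$ by $-v$ if necessary, write $v=\bar f$ with $0\le s\le5$. By
\eqref{e:norm} we have $s\le3$. Suppose that $f(p)<0$. The values of $f$ on the other
points of the lines through $p$ add up to $8(s-f(p))$, whereas $f$ has total $10s$.
So the negative values of $f$ add up to at most $2s+8f(p)$. As $a(a-1)/2\ge|a|$ for
negative integers $a$, we conclude that
\begin{equation}\label{e:neg}
x\ge8|f(p)|-2s\qquad\text{whenever }f(p)<0.
\end{equation}

Let $s=0$ and $f\ne0$. Applying \eqref{e:neg} to $f$ and to $-f$ shows that the
norm $2x$ is at least $16$, and is at least $32$ unless all values lie in
$\{0,\pm1\}$. Next let $s=1$. Either $f\ge0$, in which case $f$ is a transversal and
the norm is $9$, or $x\ge6$ and the norm is $21$ or $23$.

Let $s=2$. Then $x\le3$, so $f\ge0$ by \eqref{e:neg}. If $x=0$ then the norm is
$16$. Otherwise $f(p)=2$ for some $p$. Now $g_p-f$ has line sum $1$, and
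$\bar g_p-\bar f$ has norm $27-36+16+2x\le13$. By the previous case, $g_p-f$ is a
transversal $X$ and $x=1$. Also $X(p)=1$. Conversely, if $p$ lies on a transversal
$X$, then $\bar g_p-\bar X$ has type $(2,18)$, and $p$ is the only point at which
$g_p-X$ equals $2$.

Finally, if $s=3$ then the norm is $21$ or $23$, by \eqref{e:norm}.
\end{proof}

\subsection{Large Cliques}

A clique $X$ of size $9$ misses exactly one line in each parallel class. A point
outside $X$ that lies on $j$ of these eight \emph{missed lines} is collinear with
$8-j$ points of $X$, and so is adjacent to $j+1$ of them. In particular, $X$ lies in
a transversal if and only if its missed lines are concurrent. A clique of size $9$
that lies in no transversal is \emph{blocked}. A clique is \emph{large} if it is
blocked or is a transversal.

\begin{lemma}\label{l:cliques}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
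\item Distinct large cliques share at most one point, and each point lies in at most
three large cliques.
\item Every vector of type $(0,18)$ is a difference of two intersecting transversals
or of two blocked cliques.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that distinct large cliques $X$ and $Y$ share two points. These points have
$10$ common neighbours, so $|X\cup Y|\le12$. As $X$ and $Y$ are maximal cliques, some
point of $X\setminus Y$ is not adjacent to some point of $Y\setminus X$, so
$|X\cap Y|\le6$. Hence $|X|=|Y|=9$ and $|X\cap Y|=6$. Each of the three points of
$Y\setminus X$ now lies on at least five of the eight lines missed by $X$. So two of
them are collinear, which is a contradiction. It follows that the large cliques
through a point use disjoint sets of at least $8$ of its $27$ neighbours. This proves
(i).

By Lemma~\ref{l:short}(i), a vector of type $(0,18)$ equals $X-Y$ for disjoint sets
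$X$ and $Y$ of size $9$. By \eqref{e:gp}, each point of $X$ has at least $7$
neighbours in $X$. Two non-adjacent points of $X$ would thus have $7$ common
neighbours, so $X$ is a clique. The same is true of $Y$. Since $X-Y\in W$, the two
cliques miss the same lines. If those lines pass through a common point, then adding
it to $X$ and $Y$ gives two intersecting transversals. If not, both cliques are
blocked.
\end{proof}

\begin{lemma}\label{l:colours}
Suppose that two distinct transversals intersect. Then the transversals can be
divided into three classes of equal size, so that two distinct transversals are
disjoint if they are in the same class and share one point otherwise.
\end{lemma}

\begin{proof}
If distinct transversals $X$ and $Y$ meet at $p$, then $g_p-X-Y$ is non-negative and
has line sum $1$, so it is a third transversal through $p$. Call such a point $p$ a
\emph{triple point}, and call two transversals \emph{parallel} if they are equal or
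disjoint. A transversal $Z$ that avoids $p$ has $Z\cdot g_p=2$ by \eqref{e:gp}. Using
Lemma~\ref{l:cliques}(i), we see that every transversal is parallel to exactly one of
the three transversals through any given triple point. In particular, every
transversal meets another one, and so contains a triple point.

Fix a triple point $p$, and colour each transversal by the transversal through $p$
to which it is parallel. For any triple point $q$, parallelism is a bijection between
the transversals through $p$ and those through $q$. So the latter have three
different colours, and therefore transversals of the same colour are parallel. Now
let $X$ and $Y$ have different colours, and choose a triple point $q\in X$. The only
transversal through $q$ that is parallel to $Y$ is the one with the colour of $Y$, so
$Y$ meets $X$. Lastly, the triple points on a transversal of one colour give a
bijection between the other two colour classes.
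\end{proof}

\section{A Lattice of Rank 27}\label{s:lattice}

We give $\Q^P$ the inner product $\ip uv=(u\cdot v)/10$, so that
$Q(v)=(v\cdot v)/20$. Duals and evenness refer to this inner product. The norm of $v$
still means $v\cdot v$.

\begin{lemma}\label{l:lattice}
There is an even lattice $K$ of rank $27$ in $W$, with $K^*\subseteq M$, that has the
following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item $K^*$ contains $\bar g_p$ for every point $p$. If some two distinct
transversals intersect, then $K^*$ contains $\bar X$ for every transversal $X$.
\item There is an isomorphism $v+K\mapsto(c_1,c_2,c_3,s,\alpha)$ from $K^*/K$ to
$\F_2^3\times\F_5\times\F_{25}$ such that $s\equiv\sigma(v)\pmod5$ and
\[
v\cdot v\equiv c_1^2+c_2^2+c_3^2\pmod4,\qquad
v\cdot v\equiv3s^2+\Nm\alpha\pmod5.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be generated by all differences $g_p-g_q$ and all differences of two disjoint
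transversals. By \eqref{e:gp}, we have $\ip{v}{g_p-g_q}=v(p)-v(q)$ for $v\in W$. Hence
$L$ spans $W$. Also, since lines have $10$ points, $M$ is precisely the set of
$v\in W$ for which all of these numbers are integers. If $X,Y,Z$ are transversals and
$X$ is disjoint from $Y$, then $(X-Y)\cdot Z\in\{0,\pm10\}$. This is clear if no two
transversals intersect, and follows from Lemma~\ref{l:colours} otherwise. The
generators of $L$ have norm $20$, $40$ or $60$. Therefore $L$ is even, $L^*\subseteq M$,
and $L^*$ contains every $\bar g_p$ and every $\bar X$.

Let $f$ be balanced with line sum $s$, and let $\ell$ be a line. Taking products with
an arbitrary $v\in W$ and using \eqref{e:gp}, we find that
\[
10\bar f=\sum_{p\in P}\big(f(p)-s\ell(p)\big)\bar g_p.
\]
The coefficients on the right add up to zero. So $10M\subseteq L$, and the exponent of
$\DD=L^*/L$ divides $10$.

Let $z\in\DD$ be the common class of the vectors $\bar g_p$. The map $\sigma$ vanishes
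on $L$, and we have $\sigma(z)=3$ and $\ip vz\equiv-\sigma(v)/10\pmod1$. Hence $z$ has
order $10$ and $\DD=\Z z\perp\DD'$, where $\DD'$ is the kernel of $\sigma$. Vectors with
$\sigma=0$ have even norm by \eqref{e:norm}, so $10Q$ vanishes on $\DD'$. Thus the
primary parts $\DD'_2$ and $\DD'_5$ of $\DD'$ are non-degenerate quadratic spaces over
$\F_2$ and $\F_5$. We claim that both have an anisotropic plane as their kernel.

Apply (F2) to \eqref{e:decomp}. The space $\Q^P$ is a sum of $100$ isometric spaces of
dimension one, and the eight spaces $V_i$ are isometric. Both of these sums have Witt
class zero. So the $5$-part of $\DD$ is Witt equivalent to the $5$-part of the
discriminant form of $\Z\one$. The latter is generated by $\one/5$, whose inner product
with itself is $2/5$. The $5$-part of $\Z z$ is generated by $2z$, and
$\ip{2z}{2z}\equiv4/5$. Hence $\DD'_5$ is Witt equivalent to the form $2a^2+4b^2$ over
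$\F_5$, which is anisotropic.

Next, $Q(5z)\equiv3/4$ and $Q(2z)\equiv2/5$, so the groups generated by $5z$ and $2z$
have Gauss sums $e(-1/8)$ and $-1$. Over either field, a hyperbolic space has Gauss sum
$1$ and the anisotropic plane has Gauss sum $-1$. By (F3), the Gauss sum of $\DD$ is
$e(27/8)=-e(-1/8)$. So $\DD'_2$ has Gauss sum $-1$, and the claim follows.

We may therefore write $\DD'=\EE\perp\HH$, where both primary parts of $\EE$ are
anisotropic planes and both primary parts of $\HH$ are hyperbolic. If two transversals
intersect, we make a particular choice of $\EE$. Take transversals with $X+Y+Z=g_p$, as
in the proof of Lemma~\ref{l:colours}. Then
\[
Q\big(a(X-Y)+b(X-Z)\big)=\tfrac9{10}(a^2+ab+b^2).
\]
The form $a^2+ab+b^2$ is anisotropic modulo $2$ and modulo $5$. So, by (F1), we can take
$\EE$ to be generated by the classes of $X-Y$ and $X-Z$.

Choose a subgroup of $\HH$ of order $|\HH|^{1/2}$ on which $Q$ vanishes, and let $K$ be
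its preimage in $L^*$. Then $K$ is even, $K^*$ contains the preimage of
$\Z z\perp\EE$, and $K^*/K\cong\Z z\perp\EE$. In particular every $\bar g_p$ lies in
$K^*$. When two transversals intersect, $K^*$ contains both $10\bar X$ and
$3\bar X=\bar g_p+(X-Y)+(X-Z)$. It therefore contains $\bar X$, $\bar Y$ and $\bar Z$.
Every transversal is congruent modulo $L$ to one of $X,Y,Z$, so (i) holds.

The element $5z$ has norm $3$ modulo $4$, and the three elements
$\delta_1,\delta_2,\delta_3$ of order $2$ in $\EE$ have norm $2$ modulo $4$. Coordinates
with respect to the basis $5z+\delta_1$, $5z+\delta_2$, $5z+\delta_3$ of the $2$-part give
the first congruence in (ii). For the second, note that $z$ has norm
$27=3\sigma(z)^2$, and identify the $5$-part of $\EE$ with $\F_{25}$ using (F1).
\end{proof}

We fix such a lattice $K$, and refer to $c_1,c_2,c_3,s,\alpha$ as the
\emph{coordinates} of $v\in K^*$.

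\section{Counting Short Vectors}\label{s:theta}

In this section we find linear equations for the numbers of vectors in $K^*$ of each
type listed in Lemma~\ref{l:short}. We use four \emph{weight functions} $w(v,m)$, where
$v\in K^*$ and $m\in\Z$. The first is the constant $1$. The other three are indexed by
$(r,k)\in\{(1,0),(0,1),(1,2)\}$. Put $\nu=-3r^2-k^2\in\F_5$, so that $\nu$ is $2$, $4$ or
$3$ respectively, and define
\[
w(v,m)=\big|\{\beta\in\F_{25}:\Nm\beta=\nu,\ \ rs+\Tr(\alpha\beta^5)+2km=0\}\big|.
\]
The number of elements of $\F_{25}$ with trace $a$ and norm $b$ is
$1-\chi(a^2-4b)=1-\chi(a^2+b)$. Hence
\begin{equation}\label{e:weights}
w(v,m)=\begin{cases}
1-\chi\big((rs+2km)^2+\nu\Nm\alpha\big)&\text{if }\alpha\ne0,\\
6&\text{if }\alpha=0\text{ and }rs+2km=0,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{An Identity from Theta Series}

A pair $(v,\mathbf m)\in K^*\times\Z^3$ is \emph{admissible} if
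$m_j\not\equiv c_j\pmod2$ for $j=1,2,3$. Define $\kappa(h)$ by
\[
\kappa(3)=30,\quad\kappa(7)=1,\quad\kappa(11)=2,\quad\kappa(15)=-1,\quad
\kappa(19)=-2,\quad\kappa(23)=1,
\]
with $\kappa(h)=0$ for all other $h\ge0$.

\begin{lemma}\label{l:theta}
Let $d\in\{1,5\}$ and $i\in\{1,2,3\}$, and put
$\Phi(v,\mathbf m)=v\cdot v+m_i^2+d\sum_{j\ne i}m_j^2$. Then each of the four weight
functions satisfies
\begin{equation}\label{e:identity}
\sum_{(v,\mathbf m)\text{ admissible}}(-1)^{m_1+m_2+m_3}\,
\kappa\big(\Phi(v,\mathbf m)\big)\,w(v,m_i)=0.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may take $i=1$. Give $\Lambda=K\times10\Z\times\big((10/d)\Z\big)^2$ the
quadratic form $Q=\Phi/20$. This is an even lattice of rank $30$, and
$\Lambda^*=K^*\times\Z^3$. Since $\Phi/20=\Phi/4-\Phi/5$, Lemma~\ref{l:lattice} shows that
its discriminant form is $\F_2^6\perp V$, as follows. The first summand has coordinates
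$c_j,m_j$ modulo $2$ and form $\sum_j(c_j^2+m_j^2)/4$. The second has coordinates
$s,\alpha,m_1$, together with $m_2,m_3$ if $d=1$, where the $m_j$ are now read modulo $5$.
Its form is
\[
-\tfrac15\big(3s^2+\Nm\alpha+m_1^2+dm_2^2+dm_3^2\big).
\]
The order of $V$ is $5^4$ or $5^6$. Its Gauss sum is $e(30/8)/e(6/8)=1$, by (F3).

Put $y=e(\tau/20)$. For $\xi\in V$, let
\[
\Psi_\xi(\tau)=\sum(-1)^{m_1+m_2+m_3}y^{\Phi(v,\mathbf m)},
\]
where the sum is over the admissible pairs whose component in $V$ is $\xi$. All exponents
here are $3$ modulo $4$, so $\Psi_\xi(\tau+1)=e(3/4)e(Q(\xi))\Psi_\xi(\tau)$.

Define $\epsilon$ on $\F_2^2$ by $\epsilon(1,0)=1$, $\epsilon(0,1)=-1$ and
$\epsilon(0,0)=\epsilon(1,1)=0$. Then $\Psi_\xi$ is a combination of the series
$\Theta_\lambda$ with coefficients $\prod_j\epsilon(c_j,m_j)$. We have
\[
\tfrac12\sum_{c,m\in\F_2}(-1)^{cc'+mm'}\epsilon(c,m)=-\epsilon(c',m').
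\]
Applying this three times, we obtain from (F4) that
\[
\Psi_\xi(-1/\tau)=-(\tau/\mathrm{i})^{15}|V|^{-1/2}
\sum_{\xi'\in V}e(-\ip{\xi}{\xi'})\Psi_{\xi'}(\tau).
\]
Now $\eta^{18}(\tau+1)=e(3/4)\eta^{18}(\tau)$ and
$\eta^{18}(-1/\tau)=(\tau/\mathrm{i})^9\eta^{18}(\tau)$. Since
$-(\tau/\mathrm{i})^6=\tau^6$, the functions $F_\xi=\Psi_\xi/\eta^{18}$ satisfy the
hypotheses of (F5).

Let $\mu\in V$ be either zero, or an element with $(s,\alpha,m_1)=(r,\beta,k)$ and any
further coordinates zero, where $(r,k)$ is one of our three pairs and $\Nm\beta=\nu$. Then
$Q(\mu)=0$. By (F5) and (F6), the function
\[
\omega(\tau)=\frac{\eta(5\tau)^2}{\eta(\tau)^{10}}\sum_{\xi\in\F_5\mu}F_\xi(\tau)
\]
is holomorphic on the upper half plane and invariant under $\Gamma_0(5)$ in weight $2$.

We claim that $\omega$ vanishes at the cusp $\infty$. For $\xi\in\F_5\mu$, the exponents in
$\Psi_\xi$ are $15$ modulo $20$, and $\eta(5\tau)^2/\eta(\tau)^{28}$ has leading term
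$y^{-15}$. So it is enough to show that no admissible pair with component $\xi\in\F_5\mu$ has
$\Phi=15$. By Lemma~\ref{l:short}, in such a pair $v$ is zero or has type $(\pm1,9)$. If
$\xi=0$, then $5$ divides $v\cdot v$, so $v=0$. But then $m_1$ is an odd multiple of $5$, and
$\Phi\ge25$. If $\xi\ne0$, then $\alpha\ne0$, so $v$ has type $(\pm1,9)$ and
$\Nm\alpha=1=s^2$. This forces $\nu=r^2$, which fails for all three pairs $(r,k)$. The claim
is proved.

Thus $\omega(\tau)\,\mathrm{d}\tau$ is a meromorphic differential on the compact curve
$X_0(5)$ whose only possible pole is at the other cusp, $0$. By the residue theorem, the
constant term of $\tau^{-2}\omega(-1/\tau)$ is zero. The transformation formulas show that
this function is a non-zero constant multiple of
\[
\frac{\eta(\tau/5)^2}{\eta(\tau)^{28}}\sum_{\xi\perp\mu}\Psi_\xi(\tau),
\]
and
\[
\frac{\eta(\tau/5)^2}{\eta(\tau)^{28}}
=y^{-23}\prod_{j\ge1}\frac{(1-y^{4j})^2}{(1-y^{20j})^{28}}
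=y^{-23}-2y^{-19}-y^{-15}+2y^{-11}+y^{-7}+30y^{-3}+O(y).
\]
Taking $\mu=0$ gives \eqref{e:identity} for $w=1$. For the other choices of $\mu$, the
condition $\xi\perp\mu$ says that $rs+\Tr(\alpha\beta^5)+2km_1=0$. Summing over $\beta$ gives
\eqref{e:identity} for the other three weight functions.
\end{proof}

\subsection{Six Equations}

Table~\ref{tab:weights} gives a name to the number of vectors of $K^*$ of each type. For
example, $T$ counts those of type $(1,9)$. We put $U=U_1+U_3$. For a vector $v$ and a weight
function $w$, let
\[
w_m=\tfrac12\big(w(v,m)+w(v,-m)\big).
\]
Then $w_3=w_2$, and $v$ and $-v$ have the same values $w_m$. The type of $v$ determines $s$
and $\Nm\alpha=v\cdot v-3s^2$, so the rest of the table can be read off from
\eqref{e:weights}.

\begin{table}[ht]
\centering
\begin{tabular}{cccccc}
\toprule
&&&\multicolumn{3}{c}{$(w_0,w_1,w_2)$ when $(r,k)$ is}\\
Type&Number&$\Nm\alpha$&$(1,0)$&$(0,1)$&$(1,2)$\\
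\midrule
$(0,0)$ &$1$  &0&$(6,6,6)$&$(6,0,0)$&$(6,0,0)$\\
$(1,9)$ &$T$  &1&$(2,2,2)$&$(0,2,1)$&$(0,2,1)$\\
$(0,16)$&$A$  &1&$(2,2,2)$&$(0,2,1)$&$(2,0,2)$\\
$(2,16)$&$B$  &4&$(2,2,2)$&$(0,1,2)$&$(0,1,2)$\\
$(0,18)$&$C$  &3&$(0,0,0)$&$(2,0,2)$&$(0,1,2)$\\
$(2,18)$&$D$  &1&$(0,0,0)$&$(0,2,1)$&$(2,1,1)$\\
$(0,20)$&$R$  &0&$(6,6,6)$&$(6,0,0)$&$(6,0,0)$\\
$(1,21)$&$U_1$&3&$(2,2,2)$&$(2,0,2)$&$(1,1,\frac32)$\\
$(3,21)$&$U_3$&4&$(2,2,2)$&$(0,1,2)$&$(0,1,2)$\\
$(0,22)$&$E$  &2&$(0,0,0)$&$(2,2,0)$&$(0,2,1)$\\
$(1,23)$&$G$  &0&$(0,0,0)$&$(6,0,0)$&$(0,3,0)$\\
$(3,23)$&$H$  &1&$(0,0,0)$&$(0,2,1)$&$(2,1,1)$\\
\bottomrule
\end{tabular}
\caption{\label{tab:weights}The vectors of norm at most $23$ in $K^*$, up to sign, and their
weights.}
\end{table}

\begin{lemma}\label{l:counts}
The number $T$ is even, and we have $A=0$, $C\ge20T$ and $C+10T\ge90$.
\end{lemma}

\begin{proof}
Add the identities \eqref{e:identity} for $i=1,2,3$. The contribution of a single vector $v$
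to this sum is shown in Table~\ref{tab:contrib}. To obtain it, note that if $v$ has norm $h$,
then an admissible $\mathbf m$ has exactly $3-(h\bmod4)$ odd entries, in positions determined
by $v$. One then lists the $\mathbf m$ with $\Phi\le23$. We give the details for $h=0$ and
$h=9$. In the other cases only entries $|m_j|\le2$ occur, and the lists are shorter.

First let $d=1$, and list $\mathbf m$ up to signs and order. For $h=0$ the possibilities are
$(1,1,1)$, $(1,1,3)$ and $(1,3,3)$. They occur $8$, $24$ and $24$ times, and contribute
\[
-30\cdot8(3w_1)-2\cdot24(2w_1+w_2)+2\cdot24(w_1+2w_2).
\]
For $h=9$ they are $(1,1,0)$, $(1,1,2)$, $(1,3,0)$ and $(1,3,2)$. They occur $4$, $8$, $8$ and
$16$ times, and contribute
\[
2\cdot4(w_0+2w_1)-8(2w_1+w_2)-2\cdot8(w_0+w_1+w_2)+16(w_1+2w_2).
\]
Now let $d=5$, and write $m_i$ first. For $h=0$, each $i$ allows $(1;1,1)$ and $(3;1,1)$, which
contribute $-16w_1+16w_2$. For $h=9$, one value of $i$ allows $(0;1,1)$ and $(2;1,1)$, which
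contribute $-8w_0+8w_2$. Each of the other two values allows $(1;1,0)$ and $(3;1,0)$, which
contribute $-4w_1+4w_2$.

\begin{table}[ht]
\centering
\begin{tabular}{ccc}
\toprule
Norm&$d=5$&$d=1$\\
\midrule
0 &$-48w_1+48w_2$    &$-768w_1+48w_2$\\
9 &$-8w_0-8w_1+16w_2$&$-8w_0+8w_2$\\
16&$0$               &$48w_1$\\
18&$-4w_0+4w_1$      &$-4w_1-8w_2$\\
20&$0$               &$-24w_1$\\
21&$0$               &$4w_0+8w_1$\\
22&$-2w_1$           &$-4w_0-2w_1$\\
23&$3w_0$            &$3w_0$\\
\bottomrule
\end{tabular}
\caption{\label{tab:contrib}The contribution of one vector to \eqref{e:identity}, summed over
$i$.}
\end{table}

We combine the two tables, counting each type with $\sigma\ne0$ twice to allow for its negative.
For $d=5$, the constant weight and the weights indexed by $(0,1)$ and $(1,2)$ give, in that
order,
\begin{align}
-2E+6G+6H&=0,\label{e:1}\\
-8C+16D-4E+36G&=0,\label{e:2}\\
4C-8D-4E+12H&=0.\label{e:3}
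\end{align}
For $d=1$, the constant weight and the weights indexed by $(1,0)$ and $(0,1)$ give
\begin{align}
-720+48A+96B-12C-24D-24R+24U-6E+6G+6H&=0,\label{e:4}\\
-4320+96A+192B-144R+48U&=0,\label{e:5}\\
16T+96A+96B-16C-32D+16U-12E+36G&=0.\label{e:6}
\end{align}

By \eqref{e:1} we have $E=3G+3H$, and so \eqref{e:3} becomes
\begin{equation}\label{e:CD}
C=2D+3G.
\end{equation}
Substituting into \eqref{e:2} gives $H=0$, and hence $E=3G$. Equation \eqref{e:5} says that
$2A+4B+U=3R+90$. With these substitutions, \eqref{e:4} reduces to $D+G=R+30$. Therefore
\begin{equation}\label{e:ninety}
C+D=3R+90=2A+4B+U.
\end{equation}
Equation \eqref{e:6} reduces to $T+6A+6B+U=C+2D$. Subtracting \eqref{e:ninety} leaves
\begin{equation}\label{e:parity}
T+4A+2B=D.
\end{equation}

Every $\bar g_p$ lies in $K^*$, so $D=10T$ by Lemma~\ref{l:short}(ii) and (iii). The two
inequalities now follow from \eqref{e:CD} and \eqref{e:ninety}, and \eqref{e:parity} shows that
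$T$ is even. Finally, a vector $v\in K^*$ of type $(0,16)$ would have $v(p)=1$ for some $p$, by
Lemma~\ref{l:short}(i). Then $\bar g_p-v$ would have norm $27-20+16$, and hence type $(3,23)$.
As $H=0$, it follows that $A=0$.
\end{proof}

As a check on the arithmetic, the lattice $A_9^3$, which arises from three genuine parallel
classes, has $(T,B,C,D,R,U)=(30,135,600,300,270,360)$ and $A=E=G=H=0$. These values satisfy
\eqref{e:1}--\eqref{e:6}.

\section{Nets with Eight Parallel Classes}\label{s:completion}

Lemma~\ref{l:counts} supplies many vectors of type $(0,18)$. We first show that blocked cliques
can account for only a few of them. Let $b$ be the number of blocked cliques.

\begin{lemma}\label{l:blocked}
At most $2b$ non-zero vectors of $K^*$ are differences of two blocked cliques.
\end{lemma}

\begin{proof}
Otherwise there are distinct blocked cliques $X,Y_1,Y_2,Y_3$ such that each $X-Y_j$ lies in
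$K^*$. The difference of any two of these four cliques is then in $K^*$. It has type $(0,16)$ or
$(0,18)$ by Lemma~\ref{l:cliques}(i), and the first is excluded because $A=0$. Let $\alpha_j$ be
the coordinate in $\F_{25}$ of $X-Y_j$. By Lemma~\ref{l:lattice}(ii), we have $\Nm\alpha_j=3$,
and $\Nm(\alpha_i-\alpha_j)=3$ for $i\ne j$.

Put $u=\alpha_2/\alpha_1$ and $u'=\alpha_3/\alpha_1$. Then $\Nm$ takes the value $1$ on each of
$u$, $u'$, $u-1$, $u'-1$ and $u-u'$. Hence $u$ and $u'$ have trace $1$, and are the two roots of
$x^2-x+1$. They are conjugate, so $\Nm(u-u')=-(u-u')^2=3$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:cliques}(i), the sizes of the large cliques add up to at most $300$.

Suppose that no two distinct transversals intersect. Then Lemmas~\ref{l:cliques}(ii)
and~\ref{l:blocked} give $C\le2b\le66$. Since $C\ge20T$ and $T$ is even, we have $T\le2$. But then
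$C+10T\le86$, contrary to Lemma~\ref{l:counts}.

So Lemma~\ref{l:colours} applies, and the transversals form three classes of some size $t$, where
$1\le t\le10$. By Lemma~\ref{l:lattice}(i) we have $T=3t$. Thus $t$ is even, and in particular
$t\ge2$. There are $6t^2$ ordered pairs of distinct intersecting transversals, and
$9b+30t\le300$. Hence
\[
60t=20T\le C\le6t^2+2b\le6t^2+\tfrac{20}3(10-t).
\]
This rearranges to $(10-t)(6t-\frac{20}3)\le0$. The second factor is positive, so $t=10$.

Each of the three classes is therefore a partition of $P$ into transversals, and transversals from
different classes share exactly one point. Adjoining the three classes to the net produces an
\net{11}{10}.
\end{proof}

\section{Nets with Six or Seven Parallel Classes}\label{s:relations}

The bound of $53$ on the dimension in \cite{DH} comes from orthogonality in the binary code of the
net. We gain one more by considering weights modulo $4$.

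\begin{proof}[Proof of Theorem~\ref{t:rel}]
Let $\CC\subseteq\F_2^{100}$ be spanned by the lines. Its words have even weight, so we can define
$q(u)\in\F_2$ to be half of the weight of $u$, modulo $2$. Then $q(u+v)=q(u)+q(v)+u\cdot v$. The sum
of two distinct parallel lines has weight $20$ and is orthogonal to every line. So the span $\CC_0$
of these sums is orthogonal to $\CC$, and $q$ vanishes on it.

Choose lines $\ell_1,\dots,\ell_k$, one from each parallel class. They span $\CC$ modulo $\CC_0$. On
a sum of $j$ of them, $q$ takes the value $j+\binom j2$, which is even for $j\in\{0,3,4,7\}$. These
are the only weights in the $[7,4]$ Hamming code, so they include all weights in the shortened
$[6,3]$ code. Let $\CC_1$ be spanned by $\CC_0$ and the words $\sum_ia_i\ell_i$, where
$(a_1,\dots,a_k)$ runs through whichever of these two codes has length $k$. Then $\CC_1$ has
codimension at most $3$ in $\CC$, and all of its weights are divisible by $4$.

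Such a code is self-orthogonal, and it can be self-dual only if its length is a multiple of $8$ (see
\cite[Ch.~2]{Ebe}). Hence $\dim\CC_1\le49$ and $\dim\CC\le52$. The number of relations that are
independent modulo the trivial ones is $9k+1-\dim\CC$. This is at least $3$ when $k=6$, and at least
$12$ when $k=7$.
\end{proof}

\section{Concluding remarks}

We now know that $2\le N(10)\le5$. The aim of the programme in \cite{DH,GW} is the stronger bound
$N(10)\le3$, and this remains open. In particular, we have not eliminated any of the nine remaining
types of relation on a \net{6}{10}. By Theorem~\ref{t:rel}, it would suffice to show that no
\net{6}{10} satisfies three relations that are independent modulo the trivial ones.

We were not able to extend our method to a \net{7}{10}. There the lattice has rank $36$, so more
coefficients of its theta series are free. At the same time \eqref{e:neg} weakens to
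$x\ge7|f(p)|-3s$, so fewer coefficients are known to vanish. A proof that $N(10)\le4$ seems to need
a further idea.

\end{document}
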